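# The steady Navier–Stokes limit of the Boltzmann equation in $L^\infty$, for non-convex domains and large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the steady hard-sphere Boltzmann equation in a smooth bounded domain of $\mathbb R^3$, with diffuse or in-flow boundary conditions, in the incompressible Navier–Stokes–Fourier scaling. We assume neither convexity nor smallness of the data. Under Leray's flux condition, nonnegative solutions exist for every small Knudsen number $\varepsilon$ and, up to a Knudsen layer, converge uniformly along subsequences to steady fluid solutions. Near every nondegenerate fluid solution the error is $O(\varepsilon)$ in $L^\infty$, which is optimal. The proof combines a version of the Wu–Guo geometric correction, valid in any smooth domain, with an $L^\infty$ estimate for the linearized equation that is uniform in $\varepsilon$.

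## 1. Problem and results

Let $\Omega\subset\mathbb R^3$ be a bounded connected $C^\infty$ domain with outer normal $n$. Put $d(x)=\operatorname{dist}(x,\partial\Omega)$ and $\gamma_\pm=\{(x,v)\in\partial\Omega\times\mathbb R^3:\pm v\cdot n>0\}$. We study
$$\varepsilon\, v\cdot\nabla_xF=Q(F,F),\qquad F=\mu+\varepsilon\sqrt\mu\,f,\qquad \mu=(2\pi)^{-3/2}e^{-|v|^2/2},\tag{1.1}$$
where $Q$ is the hard-sphere collision operator. In the usual notation this is
$$\varepsilon v\cdot\nabla f+Lf=\varepsilon\Gamma(f,f),$$
with $\Gamma$ symmetric and $Lf=-2\Gamma(\sqrt\mu,f)=\nu f-Kf$. We write the elements of $\ker L$ as
$$\mathbf m[p,u,\theta]=\Big(p+u\cdot v+\theta\,\tfrac{|v|^2-5}{2}\Big)\sqrt\mu .$$
Let $P$ be the orthogonal projection onto $\ker L$, and $f^\perp=f-Pf$.

Fix $0<\beta<1/4$, and set $w=e^{\beta|v|^2}$ and $\|f\|=\operatorname{ess\,sup}w|f|$. For solutions the supremum is over both $\Omega\times\mathbb R^3$ and $\partial\Omega\times\mathbb R^3$, and $X$ denotes the resulting Banach space. For boundary data it is over $\gamma_-$. For sources we use $\|S\|_*=\|S/\nu\|$, taken over $\Omega\times\mathbb R^3$. A *solution* is a mild solution with $f\in X$.

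We treat two boundary conditions, labelled by $\alpha\in\{0,1\}$.

**Diffuse reflection ($\alpha=1$).** Let $u_w,\theta_w$ be smooth on $\partial\Omega$, with $u_w\cdot n=0$. We require $\iint F=|\Omega|$ and, on $\gamma_-$,
$$F=M_w\int_{v'\cdot n>0}F\,v'\cdot n\,dv',\qquad M_w=\frac{1}{2\pi(1+\varepsilon\theta_w)^2}\exp\Big(-\frac{|v-\varepsilon u_w|^2}{2(1+\varepsilon\theta_w)}\Big).$$

**In-flow ($\alpha=0$).** On $\gamma_-$ we prescribe $F=\mu+\varepsilon\sqrt\mu\,g^\varepsilon\ge0$, where $\|g^\varepsilon-g^0\|\le C\varepsilon$. Here $g^0\in C^\infty(\partial\Omega\times\mathbb R^3)$, and $g^0$ and all its derivatives are $O(e^{-\beta_2|v|^2})$ for some $\beta_2>\beta$. The Milne problem then determines smooth $u_w,\theta_w$ and a constant $\bar p$, with $\int_{\partial\Omega}u_w\cdot n=0$ (see §5).

The limit system is
$$-\kappa_1\Delta u+u\cdot\nabla u+\nabla\Pi=0,\quad \operatorname{div}u=0,\quad -\kappa_2\Delta\theta+u\cdot\nabla\theta=0,\quad (u,\theta)|_{\partial\Omega}=(u_w,\theta_w).\tag{1.2}$$
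Let $\Sigma$ be the set of all $m=\mathbf m[p,u,\theta]$ where $(u,\theta)$ is a smooth solution of (1.2). The constant $p$ is $\bar p$ if $\alpha=0$, and the mean of $\theta$ if $\alpha=1$.

We call $m$ *nondegenerate* if the Navier–Stokes equations linearized at $u$, with zero boundary values, have only the zero velocity as a solution. This holds, for example, whenever $\|u\|_\infty$ is small, whatever the size of $\theta_w$.

Let $b^\varepsilon=0$ if $\alpha=1$. If $\alpha=0$, let $b^\varepsilon$ be the geometrically corrected Knudsen layer (5.2). It satisfies $w|b^\varepsilon|\le Ce^{-\sigma d/\varepsilon}$ for some $\sigma>0$.

**Theorem 1.** *For either boundary condition, and data of any size, the following hold.*

**(a)** *Suppose $u_w$ has zero flux through each component of $\partial\Omega$. This is automatic if $\alpha=1$ or if $\partial\Omega$ is connected. Then for all small $\varepsilon$ there is a solution with $F^\varepsilon\ge0$ and $\|f^\varepsilon\|\le C$.*

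**(b)** *Every sequence of solutions with $\varepsilon\to0$ and $\|f^\varepsilon\|$ bounded has a subsequence along which $\|f^\varepsilon-m-b^\varepsilon\|\to0$ for some $m\in\Sigma$.*

**(c)** *Let $m\in\Sigma$ be nondegenerate. There is $\delta>0$ such that, for all small $\varepsilon$, exactly one solution satisfies $\|f^\varepsilon-m-b^\varepsilon\|\le\delta$. It has $F^\varepsilon\geq0$ and*
$$\|f^\varepsilon-m-b^\varepsilon\|\le C\varepsilon .$$
*The left side is at least $c\varepsilon$, with $c>0$, unless $v\cdot\nabla m\equiv\Gamma(m,m)$.*

For instance, the lower bound applies to a diffusely reflecting wall at rest with any nonconstant $\theta_w$.

The main tool is a substitute for the maximum principle. On $\partial\Omega$ put
$$z(f)=\sqrt{2\pi}\int_{v\cdot n>0}f\sqrt\mu\,v\cdot n\,dv,\qquad P_\gamma f=z(f)\sqrt\mu .$$

**Theorem 2.** *Let $\sigma>0$. There are $C,\varepsilon_0$, depending only on $\Omega,\beta,\sigma$, with the following property. If $\varepsilon\le\varepsilon_0$, $Ph=0$, and $f\in X$ solves*
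$$\varepsilon v\cdot\nabla f+Lf=\varepsilon h+S,\qquad f|_{\gamma_-}=\alpha P_\gamma f+g,\qquad \alpha\iint f\sqrt\mu=0,\tag{1.3}$$
*then $\|f\|\le C\big(\|g\|+\|h\|_*+\|e^{\sigma d/\varepsilon}S\|_*\big)$.*

### Previous results

Wu and Guo [WG] showed, for neutron transport in a disk, that the flat Knudsen layer is wrong at order one near grazing velocities. They repaired it by letting the layer follow the true characteristics. For (1.1), the best results I know are the following. All rates refer to $f$.

| Work | Domain | Boundary condition | Data | Error |
|---|---|---|---|---|
| Esposito–Guo–Kim–Marra [EGKM] | general, 3D | diffuse | small | $\varepsilon^{1/2}$ in $L^2$ |
| Ouyang–Wu [OW] | general, 3D | in-flow | small | $\varepsilon^{1/2}$ in $L^2$ |
| Wu [W1] | disk | in-flow | small | convergence in $L^\infty$ |
| Wu [W2] | convex, 2D | diffuse | small | $\varepsilon^{1-\delta}$ in $L^\infty$ |
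| Wu–Ouyang [WO] | convex, 3D | diffuse | small | $\varepsilon^{1/3-\delta}$ in $L^\infty$ |
| **Theorem 1(c)** | **general, 3D** | **both** | **any size, $m$ nondegenerate** | **$\varepsilon$ in $L^\infty$** |

Ouyang and Wu [OW, §2.1] describe $L^\infty$ convergence in non-convex domains as "far from reach". They also note that the in-flow case is open in $L^\infty$ even for general convex domains. Bifurcating flows have been treated in special symmetric geometries [AN], but I know of no earlier large-data result in a general domain. Theorem 1(a) is a kinetic counterpart of Leray's existence theorem [Le].

Unlike [EGKM], we include no external force, and we do not try to minimize smoothness assumptions.

### Method and credit

We keep the idea of [WG], that the layer must be transported along the true rays. We implement it by one exact transport step, with the gain term taken from the flat layer. The resulting error passes through the averaging operator $K$, which makes it $O(\varepsilon)$. The corrected layer is never differentiated across characteristics, so convexity plays no role.

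Theorem 2 converts this residual into an $O(\varepsilon)$ error. Its proof uses Guo's $L^2$–$L^\infty$ argument [Gu], also used in [WG], but only on balls of radius $\varepsilon$. The local $L^2$ norms are controlled at all larger scales, in the spirit of Avellaneda and Lin [AL]. The test functions are localized versions of those in [OW]. The truncation used for positivity is due to Arkeryd and Nouri [AN].

## 2. Standard facts

**Collision operator** [CIP, Gu, BGL]. Let $\langle\cdot,\cdot\rangle$ and $|\cdot|_2$ refer to $L^2(\mathbb R^3_v)$, and put $|f|_\nu=|\nu^{1/2}f|_2$. We have $\nu_0\langle v\rangle\le\nu\le C\langle v\rangle$, $\langle Lf,f\rangle\ge c|f^\perp|_\nu^2$ and $P\Gamma=0$. Also
$$\|\Gamma(f,f')\|_*\le C\|f\|\|f'\|,\qquad |\langle\Gamma(f,f'),f''\rangle|\le C|f|_\nu|f'|_\nu|f''|_\nu,$$
and $\|L^{-1}h\|\le C\|h\|_*$ if $Ph=0$. The operator $K$ commutes with rotations and has kernel
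$$k(v,v')=\frac{c_1}{|v-v'|}\exp\Big(-\frac{|v-v'|^2}8-\frac{(|v|^2-|v'|^2)^2}{8|v-v'|^2}\Big)-c_2|v-v'|e^{-(|v|^2+|v'|^2)/4}.$$
Hence, for $0\le\beta'<1/4$,
$$\Big(|k|+\frac{|v-v'|}{\langle v\rangle}|\nabla_vk|\Big)e^{\beta'(|v|^2-|v'|^2)}\le \frac{Ce^{-c|v-v'|^2}}{|v-v'|}.\tag{2.1}$$
In particular $\|Kf\|\le C\|f\|$ and $|Kf(v)|\le C|f|_2$.

Put $A=(v\otimes v-\frac13|v|^2I)\sqrt\mu$, $B=\frac12v(|v|^2-5)\sqrt\mu$, $\hat A=L^{-1}A$ and $\hat B=L^{-1}B$. The constants $\kappa_1,\kappa_2>0$ are defined by
$$\langle\hat A_{ij},A_{kl}\rangle=\kappa_1(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}),\qquad\langle\hat B_i,B_j\rangle=\tfrac52\kappa_2\delta_{ij}.\tag{2.2}$$
The mixed products vanish by parity. For $m=\mathbf m[p,u,\theta]$ one has $\Gamma(m,m)=\frac12L(m^2/\sqrt\mu)$, and
$$\langle vm,m\rangle=2pu,\qquad\langle\Gamma(m,m),\hat A\rangle=u\otimes u-\tfrac13|u|^2I,\qquad\langle\Gamma(m,m),\hat B\rangle=\tfrac52u\theta.\tag{2.3}$$
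If $p$ is constant and $\operatorname{div}u=0$, then $v\cdot\nabla m=A:\nabla u+B\cdot\nabla\theta$.

**Stokes system** [Ga, Chs. III–IV; So]. We use the usual $W^{k,q}$ estimates for the Dirichlet problem. We also use the Green matrix bounds. The solution of
$$-\kappa_1\Delta\xi+\nabla q=a,\quad\operatorname{div}\xi=0,\quad\xi|_{\partial\Omega}=0,\quad\textstyle\int q=0$$
is $\xi(y)=\int G(x,y)a(x)\,dx$, $q(y)=\int G'(x,y)\cdot a(x)\,dx$, where
$$|\nabla_x^j\nabla_y^kG|\le C|x-y|^{-1-j-k}\ \ (j+k\le2),\qquad|\nabla_x^j\nabla_y^kG'|\le C|x-y|^{-2-j-k}\ \ (j+k\le1).$$
Moreover $G=0$ if $x$ or $y$ lies on $\partial\Omega$, and $G'=0$ if $x$ does. Integrating from nearest boundary points gives
$$\frac{|G|}{d(y)}+|\nabla_yG|+|G'|\le CH(x,y),\qquad H(x,y):=\min\Big(\frac1{|x-y|^2},\frac{d(x)}{|x-y|^3}\Big).\tag{2.4}$$
The Green function of the Laplacian obeys the same bounds as $G$.

For $Ph=0$, define $\mathcal G_0h=\mathbf m[p_h,u_h,\theta_h]$ by
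$$-\kappa_1\Delta u_h+\nabla\Pi_h=-\operatorname{div}\langle h,\hat A\rangle,\quad\operatorname{div}u_h=0,\quad-\tfrac52\kappa_2\Delta\theta_h=-\operatorname{div}\langle h,\hat B\rangle,$$
with zero boundary values and $p_h=\alpha|\Omega|^{-1}\int\theta_h$. Then
$$\|\mathcal G_0h\|\le C\|(u_h,\theta_h)\|_{W^{1,4}}\le C\|(\langle h,\hat A\rangle,\langle h,\hat B\rangle)\|_{L^4(\Omega)}\le C\|h\|_*.\tag{2.5}$$
In particular $\mathcal G_0$ is a compact operator into $X$.

**Geometry.** For $x\in\bar\Omega$, let $\Omega_s(x)$ and $\Delta_s(x)$ be the parts of $\Omega$ and $\partial\Omega$ within distance $s$ of $x$. Since $|\Omega_s(x)\cap\{d<t\}|\le Cts^2$, for each fixed $c>0$ we have
$$\int_{\Omega_s(x)}e^{-cd/\varepsilon}\le C\varepsilon s^2\qquad(s>0).\tag{2.6}$$
Write $x_t=x-\varepsilon tv$ and $\tau=\inf\{t>0:x_t\notin\Omega\}$. A mild solution of $\varepsilon v\cdot\nabla f+Lf=S$ satisfies, almost everywhere,
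$$f(x,v)=e^{-\nu\tau}f(x_\tau,v)+\int_0^\tau e^{-\nu t}(Kf+S)(x_t,v)\,dt.$$
Green's formula and the chain rule hold for such functions, by integration along lines.

## 3. The uniform estimate

Define
$$[f]_s=\sup_{x\in\bar\Omega}\Big(s^{-3}\int_{\Omega_s(x)}|f|_\nu^2\Big)^{1/2}.$$
For functions of $x$ alone, the absolute value replaces $|\cdot|_\nu$. By covering, $[f]_s\le C[f]_r$ whenever $s\ge r$.

**Lemma 3.** *Let $0\le\lambda\le1$, let $\varepsilon$ be small, and let $f\in X$ solve*
$$\varepsilon v\cdot\nabla f+\nu f-\lambda Kf=S,\qquad f|_{\gamma_-}=\lambda\alpha P_\gamma f+g.\tag{3.1}$$
*Then $\|f\|\le C(D_0+[f]_\varepsilon)$, where $D_0=\|g\|+\|S\|_*$ and $C$ is independent of $\varepsilon$ and $\lambda$.*

*Proof.* Put $E(x,v)=\int_0^\tau e^{-\nu t}|Kf|(x_t,v)\,dt$, and
$$z_*=\sup|z(f)|,\qquad f_*=\sup_x\int|f|\,dv,\qquad E_*=\sup_x\int E\,dv .$$
The mild formulation gives
$$|f|\le D_0/w+z_*e^{-\nu\tau}\sqrt\mu+E.\tag{3.2}$$
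For large $|v|$ we have $wE\le C\|f\|/\nu\le\frac12\|f\|$. For the remaining $v$ we have $wE\le C\sup_x|f|_2\le C(\|f\|f_*)^{1/2}$. Hence $\|f\|\le C(D_0+z_*+f_*)$. Integrating (3.2) in $v$ gives $f_*\le C(D_0+z_*)+E_*$.

On $\gamma_+$, the interior ball condition gives $\tau\ge c\,v\cdot n/(\varepsilon|v|^2)$. Thus $\sqrt{2\pi}\int_{v\cdot n>0}e^{-\nu\tau}\mu\,v\cdot n\,dv\le\frac12$ for small $\varepsilon$, and (3.2) gives $z_*\le C(D_0+E_*)$. Therefore $\|f\|\le C(D_0+E_*)$.

In the double integral $\int E\,dv$, the region where $|v|>V$ or $t\notin[V^{-1},V]$ contributes $o(1)\|f\|$ as $V\to\infty$. On the rest, use $|Kf|\le C|f|_2$ and substitute $y=x-\varepsilon tv$. This part is at most
$$C\int_{1/V}^V(\varepsilon t)^{-3}\int_{\Omega_{\varepsilon V^2}(x)}|f(y)|_2\,dy\,dt\le C_V[f]_\varepsilon .$$
Taking $V$ large finishes the proof. ∎

By (2.5), the next proposition implies Theorem 2.

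**Proposition 4.** *In the setting of Theorem 2, $\|f\|\le CD$, where*
$$D=\|g\|+\|e^{\sigma d/\varepsilon}S\|_*+\varepsilon^{1/2}\|h\|_*+\|\mathcal G_0h\|.$$

*Proof.* Write $Pf=\mathbf m[p,u,\theta]$, and let $p_U$ be the mean of $p$ over a set $U$.

If $\alpha=1$, replace $f$ by $f-p_\Omega\sqrt\mu$. This preserves the equation and the boundary condition. The mass condition bounds the subtracted constant by a multiple of the norm of the new function. So for $\alpha=1$ we may assume $p_\Omega=0$ in place of the mass condition.

Let $R\ge1$ be a large number, fixed at the end. Constants $C$ in Steps 1–4 do not depend on $R$. Put
$$r=R\varepsilon,\qquad N=[f]_r,\qquad\Lambda^2=D^2+D\|f\|.$$
On the boundary put $f^\gamma=f-\alpha P_\gamma f$, $|f^\gamma|_\gamma^2=\int(f^\gamma)^2|v\cdot n|\,dv$, and
$$\{f\}_s=\sup_{x\in\bar\Omega}\Big(s^{-2}\int_{\Delta_s(x)}|f^\gamma|_\gamma^2\Big)^{1/2}.$$
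We will show that $N\le C\Lambda$ for a suitable $R$.

**Step 1: local energy.** Let $s\ge r$. Take $0\le\chi\le1$, equal to $1$ within distance $s$ of $x$, vanishing beyond distance $2s$, and with $|\nabla\chi|\le C/s$. Testing (1.3) with $\chi f$ gives
$$\int\chi\langle Lf,f\rangle+\frac\varepsilon2\int_{\partial\Omega}\chi\langle(v\cdot n)f,f\rangle=\frac\varepsilon2\int\nabla\chi\cdot\langle vf,f\rangle+\varepsilon\int\chi\langle h,f^\perp\rangle+\int\chi\langle S,f\rangle .\tag{3.3}$$
We estimate the terms as follows.

- We have $f^\gamma=g$ on $\gamma_-$, and $z(f^\gamma)=0$ if $\alpha=1$. Hence $\langle(v\cdot n)f,f\rangle\ge|f^\gamma|_\gamma^2-C\Lambda^2$.
- The $h$ term is at most $\frac12\int\chi\langle Lf,f\rangle+C\varepsilon^2|\Omega_{2s}(x)|\|h\|_*^2$. The last term is at most $C\varepsilon s^2D^2$, since $\Omega$ is bounded.
- The $S$ term is at most $C\varepsilon s^2D\|f\|$, by (2.6).
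- By (2.3), $|\langle vf,f\rangle|\le C|f|_\nu(|p|+|f^\perp|_\nu)$.

Dividing by $\varepsilon s^2$, we obtain
$$\frac s\varepsilon[f^\perp]_s^2+\{f\}_s^2\le C\Lambda^2+CN\big([p]_{2s}+[f^\perp]_{2s}\big).\tag{3.4}$$
The last bracket is at most $CN$. So
$$[f^\perp]_s\le C(\varepsilon/s)^{1/2}(N+\Lambda)\qquad(s\ge r).\tag{3.5}$$

**Step 2: oscillation of the pressure.** The momentum balance reads
$$\nabla p=-\operatorname{div}\langle f^\perp,A\rangle+\varepsilon^{-1}\langle S,v\sqrt\mu\rangle .\tag{3.6}$$
There is $s_0>0$ such that, for $s\le s_0$, the set $U=\Omega_s(x)$ is star-shaped with respect to a ball of radius $s/8$. Indeed, near the boundary $\Omega$ is locally the region above a graph of slope at most $1/100$, and one can centre the ball at height $s/2$ above $x$. We take $\varepsilon\le s_0/R$.

By Bogovskii's theorem [Ga, §III.3], $p-p_U=\operatorname{div}\xi$ for some $\xi\in H_0^1(U)$ with $\|\nabla\xi\|_2\le C\|p-p_U\|_{L^2(U)}$. The constant is independent of $x$ and $s$. Hardy's inequality in $\Omega$ and (2.6) give
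$$\varepsilon^{-1}\int_Ue^{-\sigma d/\varepsilon}|\xi|\le\big\|\tfrac d\varepsilon e^{-\sigma d/\varepsilon}\big\|_{L^2(U)}\|\xi/d\|_2\le C\varepsilon^{1/2}s\|\nabla\xi\|_2 .$$
Testing (3.6) with $\xi$ and using (3.5), we find
$$s^{-3/2}\|p-p_U\|_{L^2(U)}\le C(\varepsilon/s)^{1/2}(N+\Lambda)\qquad(r\le s\le s_0).$$
The same argument on $\Omega$ gives $\|p-p_\Omega\|_2\le C\varepsilon^{1/2}(N+\Lambda)$. Now compare the means of $p$ over $\Omega_s(x),\Omega_{2s}(x),\dots$, up to radius about $s_0$, and then over $\Omega$. The differences are bounded by a geometric series. Hence
$$[p-p_\Omega]_s\le C(\varepsilon/s)^{1/2}(N+\Lambda)\qquad(s\ge r).\tag{3.7}$$

**Step 3: mean pressure and traces.** We claim that $|p_\Omega|\le C\Lambda$. Only $\alpha=0$ needs proof. In that case (3.3) with $\chi\equiv1$ gives $\int_{\partial\Omega}|f|_\gamma^2\le C\Lambda^2$. Testing (1.3) with $(x\cdot v)\sqrt\mu$ gives
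$$3\int_\Omega p=\int_{\partial\Omega}\langle(v\cdot n)f,(x\cdot v)\sqrt\mu\rangle-\varepsilon^{-1}\int_\Omega\langle S,(x\cdot v)\sqrt\mu\rangle,$$
and the claim follows from (2.6).

Put $\Theta=R^{-1/4}N+R^{1/4}\Lambda$. Inserting the claim, (3.5) and (3.7) into (3.4) gives $\{f\}_s^2\le C(\Lambda^2+N\Lambda+R^{-1/2}N^2)$. Thus
$$\sup_{s\ge r}\{f\}_s+[p]_r+\sum_{j\ge0}[f^\perp]_{2^jr}\le C\Theta.\tag{3.8}$$

**Step 4: velocity and temperature.** Fix $x_0\in\bar\Omega$ and $a=(a',a'')\in C_c^\infty(\Omega_r(x_0);\mathbb R^3\times\mathbb R)$ with $\|a\|_2=r^{-3/2}$. Then $\|a\|_1\le C$. Solve
$$-\kappa_1\Delta\xi+\nabla q=a',\qquad\operatorname{div}\xi=0,\qquad-\tfrac52\kappa_2\Delta\psi=a'',$$
with $\xi=0$ and $\psi=0$ on $\partial\Omega$, and $\int q=0$. Set
$$\Phi_1=\hat A:\nabla\xi+\hat B\cdot\nabla\psi-q\sqrt\mu,\qquad\Phi=\mathbf m[0,\xi,\psi]+\varepsilon\Phi_1 .$$
Then $(-\varepsilon v\cdot\nabla+L)\Phi=-\varepsilon^2v\cdot\nabla\Phi_1$, and $\Phi=\varepsilon\Phi_1$ on $\partial\Omega$. By (2.2),
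$$-\langle Pf,v\cdot\nabla\Phi_1\rangle=u\cdot a'+\theta a''.$$
Also $\langle(v\cdot n)\sqrt\mu,\Phi_1\rangle=0$, so $f$ may be replaced by $f^\gamma$ in the boundary term. Testing (1.3) with $\varepsilon^{-2}\Phi$ therefore gives
$$\int(u\cdot a'+\theta a'')=\int\langle f^\perp,v\cdot\nabla\Phi_1\rangle-\int_{\partial\Omega}\langle(v\cdot n)f^\gamma,\Phi_1\rangle+\int\langle h,\Phi_1\rangle+\varepsilon^{-2}\int\langle S,\Phi\rangle .$$
Call the four terms $I_1,\dots,I_4$, and let $Z=(\nabla\xi,q,\nabla\psi)$. Elliptic estimates and the trace inequality give
$$\|Z\|_2\le C\|a\|_{6/5}\le Cr^{-1/2},\qquad\|Z\|_{H^1}\le Cr^{-3/2},\qquad\|Z\|^2_{L^2(\partial\Omega)}\le C\|Z\|_2\|Z\|_{H^1}\le Cr^{-2}.$$

*The term $I_1$.* The set $\Omega_{2r}(x_0)$ contributes at most $C[f^\perp]_{2r}$. Outside it, $|\nabla Z(y)|\le C|y-x_0|^{-3}$. Summing over dyadic shells gives $|I_1|\le C\sum_j[f^\perp]_{2^jr}\le C\Theta$.

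*The term $I_2$.* The set $\Delta_{2r}(x_0)$ contributes at most $C\{f\}_{2r}$. On the rest of the boundary use $|Z(y)|\le C\int H(x,y)|a(x)|\,dx$. For such $y$ and $x\in\operatorname{supp}a$, we have $|x-y|\ge\ell:=\max(r,d(x))$. Moreover
$$\int_{\partial\Omega\cap\{|y-x|\ge\ell\}}\frac{d(x)}{|x-y|^3}|f^\gamma|_\gamma\,dS_y\le C\sum_{j\ge1}\frac{d(x)}{2^j\ell}\{f\}_{2^j\ell}\le C\Theta .$$
Hence $|I_2|\le C\Theta$.

*The term $I_3$.* By the definition of $\mathcal G_0$, $I_3=\int(u_h\cdot a'+\theta_ha'')$. So $|I_3|\le CD$.

*The term $I_4$.* By (2.4), $|\Phi(y)|_2\le C(d(y)+\varepsilon)\int H(x,y)|a(x)|\,dx$. Hence
$$|I_4|\le CD\sup_x\int_\Omega\varepsilon^{-1}e^{-\sigma d(y)/(2\varepsilon)}H(x,y)\,dy .$$
Where $|y-x|<d(x)/2$, the factor in front of $H$ is at most $C/d(x)$, and the integral of $H$ is at most $Cd(x)$. By (2.6), the shell $2^{j-1}d(x)\le|y-x|<2^jd(x)$, $j\ge0$, contributes at most $C2^{-j}$. So $|I_4|\le CD$.

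Taking the supremum over $a$ and $x_0$ gives $[(u,\theta)]_r\le C\Theta$.

**Step 5: conclusion.** Together with (3.8), this gives $N\le C(R^{-1/4}N+R^{1/4}\Lambda)$. Fix $R$ so that $CR^{-1/4}\le\frac12$. Then $[f]_\varepsilon\le R^{3/2}N\le C\Lambda$. Lemma 3 yields $\|f\|\le CD+C(D\|f\|)^{1/2}$, and so $\|f\|\le CD$. ∎

## 4. The linear solution operators

**Lemma 5.** *Let $\varepsilon$ be small, $Ph=0$, and $\|h\|_*+\|g\|<\infty$. If $\alpha=1$, assume $\int_{\gamma_-}g\sqrt\mu\,|v\cdot n|=0$. Then (1.3) with $S=0$ has a unique solution.*

*Proof.* Uniqueness follows from Theorem 2. For existence, fix $\varepsilon$ and consider (3.1) with source $\varepsilon h$ and $\lambda<1$. Testing with $f$ gives
$$(1-\lambda)\int|f|_\nu^2\le CD_0(D_0+\|f\|).$$
By Lemma 3, $\|f\|\le C_\varepsilon D_0/(1-\lambda)$. This bound holds for arbitrary sources and boundary data. The problem with $\lambda=0$ is solved explicitly, so the method of continuity gives a solution $f_\lambda$ for every $\lambda<1$.

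The function $f_\lambda$ solves the $\lambda=1$ equation with the extra source $-(1-\lambda)Kf_\lambda$ and the extra boundary datum $-(1-\lambda)\alpha P_\gamma f_\lambda$. Let $c_\lambda=\alpha|\Omega|^{-1}\iint f_\lambda\sqrt\mu$. Theorem 2 gives
$$\|f_\lambda-c_\lambda\sqrt\mu\|\le C_\varepsilon\big(D_0+(1-\lambda)\|f_\lambda\|\big).$$
If $\alpha=1$, testing (3.1) with $\sqrt\mu$ and dividing by $1-\lambda$ gives
$$\iint\nu f_\lambda\sqrt\mu+\varepsilon\int_{\gamma_+}f_\lambda\sqrt\mu\,v\cdot n=0.$$
Hence $|c_\lambda|\le C\|f_\lambda-c_\lambda\sqrt\mu\|$.

In both cases $f_\lambda$ stays bounded as $\lambda\to1$. By Theorem 2 applied to differences, $f_\lambda-c_\lambda\sqrt\mu$ converges in $X$. The limit is the required solution. ∎

Write this solution as $\mathcal B_\varepsilon g+\mathcal G_\varepsilon h$. By Theorem 2, both operators are bounded uniformly in $\varepsilon$. The next lemma is what allows large data.

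**Lemma 6.** *$\mathcal G_\varepsilon\to\mathcal G_0$ in operator norm.*

*Proof.* Let $\mathcal D$ be the set of $m'=\mathbf m[p',u',\theta']$ with $u',\theta'\in C_c^\infty(\Omega)$, $\operatorname{div}u'=0$ and $p'=\alpha|\Omega|^{-1}\int\theta'$. For such $m'$, the function $h'=v\cdot\nabla m'$ satisfies $Ph'=0$ and $\mathcal G_\varepsilon h'=m'=\mathcal G_0h'$. Proposition 4 applied to $h-h'$ gives
$$\|(\mathcal G_\varepsilon-\mathcal G_0)h\|\le C\varepsilon^{1/2}(\|h\|_*+\|h'\|_*)+C\|\mathcal G_0h-m'\|.$$
Compactly supported smooth solenoidal fields are dense among the solenoidal fields of $W_0^{1,4}$. So the precompact set $\{\mathcal G_0h:\|h\|_*\le1\}$ lies in the closure of $\mathcal D$. For each $\delta>0$, finitely many $m'\in\mathcal D$ approximate this whole set within $\delta$. Thus $\limsup_{\varepsilon\to0}\|\mathcal G_\varepsilon-\mathcal G_0\|\le C\delta$. ∎

## 5. The geometrically corrected layer

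In this section $\alpha=0$. Fix $\beta<\beta_1<\min(\beta_2,1/4)$. The letter $W$ denotes a function $C\langle v\rangle^ke^{-\beta_1|v|^2}$, where $C$ and $k$ may change from line to line.

### The flat layer

We use the Milne theorem of Bardos–Caflisch–Nicolaenko [BCN], in the sup-norm form of Golse–Poupaud [GP].

> Let $n$ be a unit vector, $\zeta=-v\cdot n$, and $|g|\le e^{-\beta_1|v|^2}$. There are a unique $\mathcal M_ng\in\ker L$ with zero normal velocity and a unique exponentially decaying $\mathfrak b(\eta,v)$ such that
> $$\zeta\partial_\eta\mathfrak b+L\mathfrak b=0\ \ (\eta>0),\qquad\mathfrak b(0,v)=g-\mathcal M_ng\ \ (\zeta>0).$$
> Moreover $|\mathcal M_ng|_2\le C$ and $|\mathfrak b|\le Ce^{-2\sigma\eta}$, with $C,\sigma>0$ independent of $g$.

Decrease $\sigma$ so that $4\sigma|v|\le\nu$. Then also $|\mathfrak b|\le Ce^{-2\sigma\eta}e^{-\beta_1|v|^2}$. To see this, use the weight $e^{2\sigma\eta}\min(M,e^{\beta_1|v|^2})$ in Duhamel's formula. By (2.1), $K$ is bounded for this weight uniformly in $M$. The time integral gives a factor $2/\nu$, which absorbs the large velocities, and bounded velocities are covered by the unweighted estimate. Now let $M\to\infty$.

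Put $e_n=(v\cdot n)\sqrt\mu-\mathcal M_n\big((v\cdot n)\sqrt\mu\big)$, and let $c_*$ be its $p$-component. By rotation invariance, $c_*$ does not depend on $n$.

We have $c_*>0$. Indeed, there is a half-space solution $f$ with zero incoming data and limit $e_n$. Its mass flux is nonzero, so $\langle\zeta f,f\rangle<0$ at $\eta=0$. This quantity is nonincreasing in $\eta$, and by (2.3) it tends to $-2c_*$.

For $y\in\partial\Omega$, let $p_0(y)$ be the $p$-component of $\mathcal M_{n(y)}g^0(y,\cdot)$, and let $\bar p$ be the mean of $p_0$ over $\partial\Omega$. Define the fluid boundary data by
$$m_w(y)=\mathbf m[\bar p,u_w,\theta_w]:=\mathcal M_{n(y)}g^0(y,\cdot)+\frac{\bar p-p_0(y)}{c_*}\,e_{n(y)}.\tag{5.1}$$
Then $u_w\cdot n=(\bar p-p_0)/c_*$ has zero integral. This is the choice made in [OW].

Put $\tilde g=g^0-m_w$. By construction there is a solution $\mathfrak b(\eta,y,v)$ of the half-space equation, with $\zeta=-v\cdot n(y)$, incoming data $\tilde g(y,\cdot)$, and $|\mathfrak b|\le We^{-2\sigma\eta}$.

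Locally, choose a smooth rotation $O(y)$ taking a fixed vector to $n(y)$. In the rotated velocity variable the half-space operator does not depend on $y$, and the data depend smoothly on $y$. So $m_w$ is smooth, and $|\nabla_y[\mathfrak b(\eta,y,O(y)v)]|\le We^{-2\sigma\eta}$.

### The correction

Choose $d_0>0$ so that $d$ and the nearest boundary point $\bar x$ are smooth functions of $x$ on $\{d\le2d_0\}$. Put $b^\flat(x,v)=\mathbf 1_{\{d<2d_0\}}\,\mathfrak b(d(x)/\varepsilon,\bar x,v)$, and define
$$b^\varepsilon(x,v)=e^{-\nu\tau}\tilde g(x_\tau,v)+\int_0^\tau e^{-\nu t}(Kb^\flat)(x_t,v)\,dt.\tag{5.2}$$
Here $\tau$ is the true exit time from $\Omega$. Thus
$$b^\varepsilon|_{\gamma_-}=\tilde g,\qquad\varepsilon v\cdot\nabla b^\varepsilon+Lb^\varepsilon=K(b^\flat-b^\varepsilon).$$
Since $d(x_t)\ge d(x)-\varepsilon t|v|$, we also have $|b^\varepsilon|\le We^{-2\sigma d/\varepsilon}$.

**Proposition 7.** $\|e^{\sigma d/\varepsilon}K(b^\flat-b^\varepsilon)\|_*\le C\varepsilon$.

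*Proof.* Integrating (2.1) over the planes $\zeta'=\text{const}$ gives, for $\psi\ge0$,
$$\int|k(v,v')|W(v')\psi(\zeta')\,dv'\le W(v)\int_{\mathbb R}e^{-c(\zeta-\zeta')^2}\psi(\zeta')\,d\zeta'.\tag{5.3}$$
The same holds with constant multiples of $1/w$ in place of $W$.

**Step 1: regularity of the gain term.** Define $J(\eta,y,v)=K\mathfrak b$ for $\eta>0$, and $J=\nu\tilde g(y,v)$ for $\eta\le0$. Duhamel's formula becomes
$$\mathfrak b(\eta,y,v)=\int_0^\infty e^{-\nu t}J(\eta-t\zeta,y,v)\,dt.\tag{5.4}$$
In the rotated variable, $K\mathfrak b$ is Lipschitz in $y$ because $K$ commutes with rotations. By (2.1) it is also Lipschitz in $v$. Undoing the rotation gives
$$|J(s,y,v)-J(s,y',v)|\le We^{-\sigma s}|y-y'|\qquad(s\in\mathbb R).\tag{5.5}$$

The half-space equation gives $|\partial_\eta\mathfrak b|\le We^{-2\sigma\eta}/|\zeta|$. So for $\eta,\eta'>0$,
$$|\mathfrak b(\eta)-\mathfrak b(\eta')|\le We^{-2\sigma\min(\eta,\eta')}|\eta-\eta'|^{1/2}|\zeta|^{-1/2}.$$
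Apply (5.3) with $\psi=|\zeta|^{-1/2}$. For $\eta>0$ and all real $\eta'$ we get
$$|J(\eta)-J(\eta')|\le We^{-2\sigma\min(\eta,\eta')}(1+\eta^{-1/2})|\eta-\eta'|^{1/2}.$$
The case $\eta'\le0$ only uses $|J|\le W$ and $|\eta-\eta'|\ge\eta$. Insert this bound in
$$\zeta\partial_\eta\mathfrak b=J-\nu\mathfrak b=\int_0^\infty\nu e^{-\nu t}\big(J(\eta)-J(\eta-t\zeta)\big)\,dt .$$
We obtain $|\partial_\eta\mathfrak b|\le We^{-2\sigma\eta}(1+\eta^{-1/2})|\zeta|^{-1/2}$. By (5.3) again, $|\partial_\eta J|\le We^{-2\sigma\eta}(1+\eta^{-1/2})$ for $\eta>0$. Allowing for the jump at $0$, we conclude that
$$|J(s,y,v)-J(s',y,v)|\le We^{-\sigma s}\varpi([s,s'])\qquad(s<s'),\tag{5.6}$$
where $\varpi=\delta_0+\mathbf 1_{\eta>0}(1+\eta^{-1/2})e^{-\sigma\eta}d\eta$ is a finite measure.

**Step 2: comparison of rays.** If $d(x)\ge d_0$, then $|b^\flat|+|b^\varepsilon|\le\varepsilon We^{-\sigma d/\varepsilon}$, which suffices. So let $d(x)=\varepsilon\eta<d_0$, $y=\bar x$ and $\zeta=v\cdot\nabla d(x)=-v\cdot n(y)$.

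Write the boundary term of (5.2) as $\int_\tau^\infty e^{-\nu t}\nu\tilde g(x_\tau,v)\,dt$. We compare the resulting integrand with that of (5.4). Times with $\varepsilon t|v|\ge d_0$ contribute at most $We^{-2\sigma d_0/\varepsilon}\le\varepsilon We^{-\sigma\eta}$.

For the other times, the integrand of (5.2) is $e^{-\nu t}J(\eta_t,y_t,v)$, where
$$(\eta_t,y_t)=\begin{cases}(d(x_t)/\varepsilon,\ \overline{x_t}),&t<\tau,\\ (\min(0,\eta-t\zeta),\ x_\tau),&t\ge\tau.\end{cases}$$
We claim that
$$|y_t-y|\le C\varepsilon t|v|,\qquad|\eta_t-(\eta-t\zeta)|\le C\varepsilon t^2|v|^2,\qquad\min(\eta_t,\eta-t\zeta)\ge\eta-t|v|.$$
The first and third bounds follow from the Lipschitz continuity of $\bar x$ and $d$. For $t<\tau$, the second is Taylor's formula for $d$. For $t\ge\tau$, Taylor's formula at the exit point gives $\eta-\tau\zeta\le C\varepsilon\tau^2|v|^2$. Since $\eta\ge0$,
$$\eta-t\zeta\le\frac t\tau(\eta-\tau\zeta)\le C\varepsilon t^2|v|^2 .$$
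This proves the claim. No sign of the curvature was used.

Let $I(s,\ell)=[s-\ell,s+\ell]$. By the claim, (5.5) and (5.6),
$$|b^\varepsilon-b^\flat|(x,v)\le We^{-\sigma\eta}\Big(\varepsilon+\int_0^\infty e^{-\nu_0t/2}\,\varpi\big(I(\eta-t\zeta,C\varepsilon t^2|v|^2)\big)\,dt\Big).\tag{5.7}$$

**Step 3: averaging.** On the shell $j-1\le|v|<j$ we have $W\le Ce^{-cj^2}/w$. By Fubini's theorem,
$$\int_{\mathbb R}\varpi\big(I(\eta-t\zeta,C\varepsilon t^2j^2)\big)\,d\zeta=2C\varepsilon tj^2\,\varpi(\mathbb R).$$
Apply (5.3) to (5.7) on each shell, integrate in $t$, and sum over $j\ge1$. This gives $w|K(b^\varepsilon-b^\flat)|\le C\varepsilon e^{-\sigma\eta}$. ∎

## 6. Proof of Theorem 1

### 6.1 Fixed point formulation

If $\alpha=1$, define $g^\varepsilon$ by $M_w=\sqrt{2\pi}(\mu+\varepsilon\sqrt\mu\,g^\varepsilon)$. Since $\int_{v\cdot n<0}M_w|v\cdot n|\,dv=1$, we have $\int_{v\cdot n<0}g^\varepsilon\sqrt\mu\,|v\cdot n|\,dv=0$ at every boundary point. Taylor expansion gives
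$$\|g^\varepsilon-g^0\|\le C\varepsilon,\qquad g^0=\Big(u_w\cdot v+\theta_w\tfrac{|v|^2-4}2\Big)\sqrt\mu .$$
In both cases the boundary condition now reads
$$f=\alpha P_\gamma f+g^\varepsilon+\alpha\varepsilon z(f)g^\varepsilon\quad\text{on }\gamma_-.$$

Let $m_0$ be defined like an element of $\Sigma$, but with the convection terms of (1.2) dropped. Both $m=m_0$ and every $m\in\Sigma$ satisfy
$$m+b^\varepsilon=\alpha P_\gamma m+g^0\quad\text{on }\gamma_-.\tag{6.1}$$
For $\alpha=1$ this follows from $z(m)=p-\theta_w/2$. For $\alpha=0$ it follows from (5.1) and (5.2).

Write $f=b^\varepsilon+\varphi$. The Boltzmann problem is equivalent to $\varphi=\mathcal T_\varepsilon\varphi$, where
$$\mathcal T_\varepsilon\varphi=\mathcal B_\varepsilon\big(g^\varepsilon+\alpha\varepsilon z(f)g^\varepsilon\big)-b^\varepsilon+\mathcal G_\varepsilon\Gamma(f,f).$$
Let $\tilde{\mathcal T}_\varepsilon$ be the same map with $\Gamma(f,f)$ replaced by $\Gamma(\tilde f,\tilde f)$, where $\tilde f=\max(f,-\sqrt\mu/\varepsilon)$. Finally put
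$$\mathcal T_0\varphi=m_0+\mathcal G_0\Gamma(\varphi,\varphi).$$
This is a smooth compact map of $X$. By (2.3) and elliptic regularity, its set of fixed points is $\Sigma$.

**Lemma 8.** *Suppose either $(m,h)=(m_0,0)$, or $m\in\Sigma$ and $h=\Gamma(m,m)$. Then*
$$\|\mathcal B_\varepsilon g^\varepsilon+\mathcal G_\varepsilon h-m-b^\varepsilon\|\le C\varepsilon.$$

*Proof.* Let $\Pi$ have mean zero and satisfy $-\kappa_1\Delta u+\nabla\Pi=-\operatorname{div}\langle h,\hat A\rangle$. Put
$$f_1=L^{-1}(h-v\cdot\nabla m)+\Pi\sqrt\mu.$$
Then $\|f_1\|+\|\nabla f_1\|\le C$. By (2.2), the moments of $v\cdot\nabla f_1$ against $\sqrt\mu$, $v\sqrt\mu$ and $\frac12(|v|^2-5)\sqrt\mu$ are
$$0,\qquad\operatorname{div}\langle h,\hat A\rangle-\kappa_1\Delta u+\nabla\Pi,\qquad\operatorname{div}\langle h,\hat B\rangle-\tfrac52\kappa_2\Delta\theta .$$
All three vanish, so $P(v\cdot\nabla f_1)=0$.

Therefore $\mathcal B_\varepsilon g^\varepsilon+\mathcal G_\varepsilon h-m-\varepsilon f_1-b^\varepsilon$ solves (1.3) with $-\varepsilon v\cdot\nabla f_1$ in place of $h$. Its boundary datum is $O(\varepsilon)$, by (6.1). Its source $S$ is $K(b^\varepsilon-b^\flat)$ if $\alpha=0$, and $0$ if $\alpha=1$. Apply Theorem 2 and Proposition 7. ∎

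**Lemma 9.** *On every ball of $X$, the maps $\mathcal T_\varepsilon-\mathcal T_0$ and $\tilde{\mathcal T}_\varepsilon-\mathcal T_0$ tend to zero uniformly, and so do their Lipschitz constants.*

*Proof.* Let $f^\sharp$ stand for $f$ or $\tilde f$. The difference in question equals
$$(\mathcal B_\varepsilon g^\varepsilon-b^\varepsilon-m_0)+\alpha\varepsilon\mathcal B_\varepsilon(z(f)g^\varepsilon)+(\mathcal G_\varepsilon-\mathcal G_0)\Gamma(f^\sharp,f^\sharp)+\mathcal G_0\Gamma(f^\sharp-\varphi,f^\sharp+\varphi).$$
The map $\varphi\mapsto f^\sharp$ is bounded and $1$-Lipschitz on the ball. So the first three terms are handled by Lemma 8, Theorem 2 and Lemma 6, respectively.

For the fourth term, (2.5) gives
$$\|\mathcal G_0\Gamma(e,e')\|\le C\big\||e|_\nu\big\|_{L^4(\Omega)}\|e'\|.$$
We have $f^\sharp-\varphi=b^\varepsilon+(f^\sharp-f)$. The layer $b^\varepsilon$ does not depend on $\varphi$, and $\||b^\varepsilon|_\nu\|_{L^4}\le C\varepsilon^{1/4}$.

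The function $\tilde f-f=(-\sqrt\mu/\varepsilon-f)_+$ is bounded by $|f|$ and is pointwise $1$-Lipschitz in $f$. Since $\beta<1/4$, it vanishes for $|v|\le V_\varepsilon$, where $V_\varepsilon\to\infty$ uniformly on the ball. So its size and its Lipschitz constant, measured in $\||\cdot|_\nu\|_{L^4}$, tend to zero. ∎

### 6.2 Positivity

**Lemma 10.** *Fix a ball in $X$. For small $\varepsilon$, every fixed point of $\tilde{\mathcal T}_\varepsilon$ in that ball gives $F\ge0$. It is therefore a fixed point of $\mathcal T_\varepsilon$.*

*Proof.* Put $\mathsf F=F/(\varepsilon\sqrt\mu)$. Its negative part is $\rho=\tilde f-f\ge0$, which vanishes for $|v|\le V_\varepsilon$. Since $\mathsf F_+=\sqrt\mu/\varepsilon+\tilde f$, the truncated equation reads
$$\varepsilon v\cdot\nabla\mathsf F=L\rho+\varepsilon\Gamma(\mathsf F_+,\mathsf F_+).$$
Where $\rho>0$, the loss part of $\Gamma(\mathsf F_+,\mathsf F_+)$ vanishes and the gain part is nonnegative. Multiplying by $-\rho$ and integrating gives
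$$\int_\Omega\langle L\rho,\rho\rangle+\frac\varepsilon2\int_{\gamma_+}\rho^2|v\cdot n|\le\frac\varepsilon2\int_{\gamma_-}\rho^2|v\cdot n|.$$
If $\alpha=0$, the right side is zero. If $\alpha=1$, the boundary condition gives $\rho\le Cz(\rho)/w$ on $\gamma_-$. By the Cauchy–Schwarz inequality,
$$\int_{\gamma_-}\rho^2|v\cdot n|\le C\Big(\int_{|v|>V_\varepsilon}\mu|v|\,dv\Big)\int_{\gamma_+}\rho^2|v\cdot n|\le\frac12\int_{\gamma_+}\rho^2|v\cdot n| .$$
In both cases $\rho(x,\cdot)\in\ker L$ for almost every $x$. An element of $\ker L$ that vanishes on a ball is zero. So $\rho=0$. ∎

### 6.3 Transfer of the degree

**Lemma 11.** *Let $\mathcal O\subset X$ be bounded and open, with $\Sigma\cap\partial\mathcal O=\emptyset$. Suppose the Leray–Schauder degree $\deg(I-\mathcal T_0,\mathcal O,0)$ is nonzero. Then for small $\varepsilon$ there is a solution $f^\varepsilon=b^\varepsilon+\varphi_\varepsilon$ with $F^\varepsilon\ge0$ and $\operatorname{dist}(\varphi_\varepsilon,\mathcal O)\to0$.*

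*Proof.* Let $\psi\in\bar{\mathcal O}$. By Lemma 9 and the contraction principle, the equation
$$\varphi=\psi+(\tilde{\mathcal T}_\varepsilon-\mathcal T_0)\varphi$$
has a unique solution $\varphi=\Psi_\varepsilon\psi$ with $\|\varphi-\psi\|\le1$. The map $\Psi_\varepsilon$ is continuous and tends uniformly to the identity.

So $\mathcal T_0\circ\Psi_\varepsilon$ is compact and tends uniformly to $\mathcal T_0$ on $\bar{\mathcal O}$. By stability of the degree, it has a fixed point $\psi\in\mathcal O$. Then $\varphi_\varepsilon=\Psi_\varepsilon\psi$ satisfies $\varphi_\varepsilon=\tilde{\mathcal T}_\varepsilon\varphi_\varepsilon$, and Lemma 10 applies. ∎

### 6.4 Conclusion

**Proof of (a).** For $0\le\lambda\le1$, the fixed points of $\varphi\mapsto m_0+\lambda\mathcal G_0\Gamma(\varphi,\varphi)$ solve (1.2) with the convection terms multiplied by $\lambda$. We recall Leray's a priori bound.

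By the flux condition and the Leray–Hopf lemma [Ga, §IX.4], $u_w$ has a solenoidal extension $U\in H^1$ with
$$\Big|\int(\xi\cdot\nabla U)\cdot\xi\Big|\le\frac{\kappa_1}2\|\nabla\xi\|_2^2\quad\text{for all solenoidal }\xi\in H_0^1 .$$
Testing with $\xi=u-U$ bounds $u$ in $H^1$, uniformly in $\lambda$. The Stokes estimates then bound $u$ in $W^{1,3}$, and next in $W^{1,4}\subset L^\infty$. The maximum principle gives $|\theta|\le\max|\theta_w|$.

So all these fixed points lie inside one ball $\mathcal O$. By homotopy invariance, $\deg(I-\mathcal T_0,\mathcal O,0)=1$. Lemma 11 gives (a).

**Proof of (b).** By Lemma 9, $\varphi_\varepsilon=f^\varepsilon-b^\varepsilon$ satisfies $\|\varphi_\varepsilon-\mathcal T_0\varphi_\varepsilon\|\to0$. Since $\mathcal T_0$ is compact, a subsequence converges in $X$ to a fixed point of $\mathcal T_0$.

**Proof of (c).** Suppose $\varphi=D\mathcal T_0(m)\varphi$. Then $\varphi=\mathbf m[p',u',\theta']$, and $(u',\theta')$ solves the linearization of (1.2) with zero boundary values. Nondegeneracy gives $u'=0$. The maximum principle then gives $\theta'=0$, and hence $p'=0$. By the Fredholm alternative, $I-D\mathcal T_0(m)$ is invertible.

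So, for some $\delta>0$, on the closed ball of radius $\delta$ about $m$,
$$\|\varphi-\varphi'\|\le C\|(I-\mathcal T_0)\varphi-(I-\mathcal T_0)\varphi'\|.$$
The degree on the ball of radius $\delta/2$ is $\pm1$, so Lemma 11 gives a nonnegative solution. By Lemma 9, the displayed inequality also holds for $\mathcal T_\varepsilon$, with constant $2C$. This gives uniqueness, and $\|\varphi_\varepsilon-m\|\le2C\|\mathcal T_\varepsilon m-m\|$. Now
$$\mathcal T_\varepsilon m-m=\big(\mathcal B_\varepsilon g^\varepsilon+\mathcal G_\varepsilon\Gamma(m,m)-m-b^\varepsilon\big)+\alpha\varepsilon\mathcal B_\varepsilon(z(m)g^\varepsilon)+\mathcal G_\varepsilon\Gamma(b^\varepsilon,2m+b^\varepsilon).$$
The first term is $O(\varepsilon)$ by Lemma 8, and the second by Theorem 2. For the third, apply Theorem 2 with $h=0$ and $S=\varepsilon\Gamma(b^\varepsilon,2m+b^\varepsilon)$, noting that $\|e^{\sigma d/\varepsilon}S\|_*\le C\varepsilon$. This proves the upper bound.

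Finally, $b^\varepsilon$ is exponentially small on compact subsets of $\Omega$. So, in the sense of distributions,
$$\varepsilon^{-1}L(f^\varepsilon-m-b^\varepsilon)=\Gamma(f^\varepsilon,f^\varepsilon)-v\cdot\nabla f^\varepsilon-\varepsilon^{-1}Lb^\varepsilon\longrightarrow\Gamma(m,m)-v\cdot\nabla m .$$
If the limit is nonzero, pairing with one fixed test function gives $\|f^\varepsilon-m-b^\varepsilon\|\ge c\varepsilon$. For a diffusely reflecting wall at rest, $u=0$, and the $\hat B$-moment of the limit is $-\frac52\kappa_2\nabla\theta$. This is nonzero when $\theta_w$ is nonconstant. ∎
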